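\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb C}
\def\C{\mathcal C}
\def\M{\mathcal M}
\def\LL{\mathcal L}
\def\g{\mathfrak g}
\def\tf{\mathfrak t}
\def\z{\mathfrak z}
\def\Ad{\operatorname{Ad}}
\def\im{\operatorname{im}}

\begin{document}

\title[Transport matrices and ergodicity in genus zero]
{Transport matrices and ergodicity of the braid-group action on compact character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using Fock--Goncharov transport matrices, we study Goldman's ergodicity conjecture for a sphere with holes and a compact simply connected group $K$ of any rank. We prove that the pure braid group acts ergodically on the moduli space of flat connections whenever at least five boundary conjugacy classes are regular. For four holes, we prove ergodicity when three classes are regular and the fourth avoids an algebraic hypersurface. For simple $K$ and at least $7\dim K$ noncentral classes, we prove ergodicity on irreducible connections with no regularity assumption. We also show that the conjecture is false without restrictions: it fails for four noncentral classes of $SU(6)$.
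\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\subsection{Flat connections on a sphere with holes}

Let $K$ be a compact, connected, simply connected Lie group of rank $r$, and let $\C_1,\dots,\C_m$ be conjugacy classes in $K$. Flat $K$-connections on a sphere with $m$ holes whose boundary holonomies lie in these classes form the moduli space
$$
\M=R/K,\qquad R=\{(A_1,\dots,A_m)\in\C_1\times\dots\times\C_m\mid A_1\cdots A_m=1\}.
$$
If nonempty, this space is connected \cite[Theorem 7.2]{AMM}. Its stratum of principal orbit type is a connected, open and dense symplectic manifold \cite[Theorem 5.9]{SL}, and we endow $\M$ with the Liouville measure of this stratum.

An element of $K$, or its class, is \emph{regular} if its centralizer is a maximal torus. For a tuple $A$ of group elements, let $\z(A)$ be the subspace of the Lie algebra fixed by all its entries. We call $A$ \emph{irreducible} if $\z(A)=0$. Irreducible tuples form a manifold $R^*\subset R$. If it is nonempty, it contains the principal stratum, so it is connected and has full measure.

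\subsection{Braid-group action and Goldman's conjecture}

The braid-group transformations
\begin{equation}\label{braid}
\beta_{i,i+1}:(\dots,A_i,A_{i+1},\dots)\mapsto(\dots,A_iA_{i+1}A_i^{-1},A_i,\dots)
\end{equation}
permute the classes, and pure braids act on $\M$ by symplectomorphisms. This is the action of the pure mapping class group of the sphere, and pure braids on any $m-1$ consecutive strands already produce all of it. It is also the nonlinear monodromy of the Schlesinger equations.

Goldman \cite{G97} proved that the mapping class group of a compact oriented surface acts ergodically when all simple factors of $K$ are $SU(2)$, and he conjectured that the restriction on $K$ is unnecessary. Pickrell and Xia proved this for closed surfaces \cite{PX1}, for all boundary classes in genus at least two, and for almost all boundary classes in genus one \cite{PX2}. Goldman, Lawton and Xia \cite{GLX} treated every boundary class for $SU(3)$ and the one-holed torus. See \cite{CMS} for a recent survey. These higher-rank results rely on nonseparating curves. To our knowledge, genus zero has remained open for every simple group of rank at least two.

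Two problems arise in genus zero. The {\bf first problem} is the sphere with four holes. For regular classes, $\dim\M=2\dim K-4r$, whereas a simple closed curve supplies only $r$ twist flows. We must show that these flows generate all directions and preserve no hypersurface. The {\bf second problem} is to pass from generic boundary classes to prescribed ones.

\subsection{Transport matrices and the results}

Chekhov and Shapiro \cite{ChS} studied the braid-group action on unipotent upper-triangular matrices by expressing these matrices through the anti-triangular transport matrices of Fock and Goncharov \cite{FG}. Matrix entries then become Laurent polynomials in log-canonical variables, Casimirs become monomials, and braids can be followed in these variables. We apply this idea to the first problem. Rescaling the variables along the edges of a triangulation gives a torus action that preserves the Casimirs. At infinity of this torus, a rescaling differs from a twist by a bounded amount. A braid-invariant function is therefore a bounded Laurent polynomial on the torus, hence a constant.

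We obtain the following results.
\begin{itemize}
\item If at least five of the classes are regular, the action on $\M$ is ergodic and even weakly mixing (Theorem~\ref{th:five}).
\item If $m=4$ and three classes are regular, the action is ergodic for every fourth class outside an algebraic hypersurface (Theorem~\ref{th:four}).
\item If $K$ is simple, at least $7\dim K$ classes are noncentral, and $R^*\ne\emptyset$, the action is ergodic (Theorem~\ref{th:many}).
\item There are four noncentral classes in $SU(6)$ for which $R^*\neq\emptyset$, $\dim\M=2$, and the action is trivial (Example~\ref{ex:six}).
\end{itemize}

The passage from Dehn twists to twist flows is due to Goldman \cite{G86,G97}; see also \cite{GX}. The strategy of proving infinitesimal transitivity outside codimension two and then sewing surfaces comes from \cite{PX1,PX2}. For $SL_2$ and four holes, invariant algebraic structures were studied by Cantat and Loray \cite{CL}.

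We proceed in the following order.

In Sec.~\ref{s:classes}, we collect facts about products of conjugacy classes.

In Sec.~\ref{s:transport}, we introduce transport matrices for the four-holed sphere and prove that braid semi-invariants do not change under edge rescalings.

In Sec.~\ref{s:Casimirs}, we deduce that these semi-invariants are Casimirs and that twist flows are infinitesimally transitive outside codimension two.

Section~\ref{s:four} contains the ergodicity theorem and the counterexample for four holes. Section~\ref{s:more} treats more holes, and Sec.~\ref{s:conclusion} lists the cases left open.

\section{Products of conjugacy classes}\label{s:classes}

Let $M$ be a product of conjugacy classes of $K$, and let $\mu:M\to K$ be the product of entries. After right translation, the image of $d\mu$ at $A$ is
\begin{equation}\label{dmu}
\sum_i\Ad(A_1\cdots A_{i-1})\im(1-\Ad A_i)=\z(A)^\perp .
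\end{equation}
The same formula holds for the complexified group.

A \emph{block} is a set $I$ of consecutive indices. We write $M_I=\prod_{i\in I}\C_i$ and $A_I=(A_i)_{i\in I}$. The cyclic rotation of a tuple in $R$ is a braid transformation, so a block can always be moved to the beginning. By (\ref{dmu}), \emph{the projection $R\to M_I$ is a submersion wherever the entries outside $I$ form an irreducible tuple}.

\begin{lemma}\label{lem:strata}
Suppose that $k\ge1$ factors of $M$ are regular classes. Then $M$ is a finite union of submanifolds $M^L$, labeled by centralizers $L$ of subtori, with the following properties. If $d=\dim K/L$, then $M^L$ has codimension at least $(k-1)d$, and $\mu|_{M^L}$ has rank at least $\dim K-2d$. The stratum $M^K$ consists of the irreducible tuples.
\end{lemma}

\begin{proof}
Since one entry is regular, $\z(A)$ lies in a Cartan subalgebra. Its centralizer $L$ contains all entries, so $\z(A)$ is the Lie algebra of the center of $L$. Let $M^L$ be the orbit-type submanifold on which $\z(A)$ is conjugate to this Lie algebra. It lies in $K\cdot\prod_i(\C_i\cap L)$. For a regular class, $\dim(\C_i\cap L)=\dim\C_i-d$, and conjugation adds at most $d$ dimensions. This gives the codimension bound. By (\ref{dmu}) for $L$, the rank is at least $\dim[L,L]$. The center of $L$ has dimension at most $d$, because the roots outside $L$ have no common kernel on its Lie algebra.
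\end{proof}

In particular, a generic pair from two regular classes is irreducible.

\begin{lemma}\label{lem:dense}
Suppose that $M$ has a regular factor or contains an irreducible tuple. For almost every $A\in M$, the element $x=\mu(A)$ is regular, and $x$ together with $\exp\z(A)$ generates a dense subgroup of the torus $Z_K(x)$.
\end{lemma}

\begin{proof}
The manifold $M$ is connected and analytic, and it is Zariski dense in its complexification. For the first assertion it thus suffices to find one complex tuple whose product has an $r$-dimensional centralizer. If there is an irreducible tuple, we use (\ref{dmu}). Otherwise, take representatives $c_i$ in one maximal torus, and let $N$ be a maximal unipotent subgroup normalized by it. If $c_j$ is regular, its complex class contains $c_jN$. The products then fill a coset $tN$ with $t$ in the torus, and such a coset contains a regular element \cite{St}.

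Now work near a point where $x$ is regular and $\dim\z(A)$ is minimal, and conjugate $x$ into a fixed maximal torus. The subspace $\z(A)$ is rational and varies continuously, so it is locally constant. By (\ref{dmu}), a nontrivial character that is trivial on $\exp\z(A)$, evaluated at $x$, has nonzero differential as a function of $A$. Almost everywhere, none of these countably many characters equals $1$.
\end{proof}

\begin{lemma}\label{lem:codim}
Split the indices into two blocks $I$ and $J$ containing at least three and at least two regular classes, respectively. The points where $A_I$ or $A_J$ is reducible form a subset of codimension at least two in $R^*$.
\end{lemma}

\begin{proof}
We have $\dim R^*=\dim M_I+\dim M_J-\dim K$. Take strata of $M_I$ and $M_J$ with parameters $d$ and $d'$, not both zero. By Lemma~\ref{lem:strata}, the equation $\mu(A_I)\mu(A_J)=1$ cuts out a subset of codimension at least $\dim K-2\min(d,d')$ in their product. Its intersection with $R^*$ therefore has codimension in $R^*$ at least
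$$
2d+d'-2\min(d,d')\ge\max(d,d')\ge2. \qedhere
$$
\end{proof}

\section{Transport matrices for the four-holed sphere}\label{s:transport}

In this section and the next we work with the complexification $G$ of $K$. We fix a maximal torus $T$, opposite unipotent subgroups $N$ and $N^-$, and the Killing form $\langle\cdot,\cdot\rangle$ on $\g$. For $w$ in the Weyl group $W$, we let $\bar w\in G$ be its standard representative, and $w_0$ is the longest element. Let $H\in\tf$ be the sum of the positive coroots and $h(z)=z^H$ the corresponding one-parameter subgroup. Then
\begin{equation}\label{h}
n\,h(z)\,n^{-1}=h(z)^{-1}\quad(n\in T\bar w_0),\qquad \lim_{z\to0}h(z)\,u\,h(z)^{-1}=1\quad(u\in N).
\end{equation}

\subsection{Framed connections and twists}

Fix regular $c_1,c_2,c_3\in T$, and let $M_\CC$ be the product of their $G$-classes. Put $A_4=(A_1A_2A_3)^{-1}$, and let $\chi:M_\CC\to T/W$ be given by the class functions of $A_4$. This map is dominant by (\ref{dmu}).

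Writing $A_i=g_ic_ig_i^{-1}$, we have $M_\CC=G^3/T^3$. The variety
$$
X=G\backslash G^3\cong G^2
$$
parametrizes flat connections on the four-holed sphere $\Sigma$ with frames at holes $1,2,3$ in which the boundary holonomies equal $c_i$. Since $G$ is simply connected and semisimple, $\CC[X]$ is factorial and its units are constants.

Let $\gamma$ be a simple closed curve with two holes on each side, and let $x$ be its holonomy. We can cut a connection along $\gamma$ and reglue it by any $t\in Z_G(x)$. We call this a \emph{twist}; the Dehn twist is the case $t=x$. For the standard curve,
\begin{equation}\label{twist}
x=A_1A_2,\qquad (g_1,g_2,g_3)\mapsto(tg_1,tg_2,g_3).
\end{equation}
Every other curve is carried to the standard one by a braid transformation, which may permute $c_1,c_2,c_3$. In particular, for every $\gamma$ the class of $x$ defines a dominant map to $T/W$.

\begin{definition}
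A nonzero function $s\in\CC[X]$ is a \emph{semi-invariant} if it is an eigenvector of $T^3$ and of all Dehn twists.
\end{definition}

\begin{lemma}\label{lem:twist}
A semi-invariant is unchanged by all twists along $\gamma$ at every point where $x$ is regular semisimple.
\end{lemma}

\begin{proof}
Let $\lambda$ be the eigenvalue of the Dehn twist. On a twist orbit, $s$ is a finite linear combination of characters of the torus $Z_G(x)$, and each character that occurs takes the value $\lambda$ at $x$. Outside countably many hypersurfaces of $X$, no nontrivial character does so. There $s$ is constant on the orbit, and the assertion follows by continuity.
\end{proof}

\subsection{Transport matrices}

Triangulate the sphere as a tetrahedron with vertices at the holes. Six arcs $e_{ij}$ then cut $\Sigma$ into four hexagons and cut each boundary circle into three \emph{corners}. Let $v_{ij}$ be the end of $e_{ij}$ on hole $i$. We orient corners as the boundary of $\Sigma$ and multiply transports along a path from left to right.

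Fix a regular $c_4\in T$, and consider connections that also have a frame at hole $4$ with holonomy $c_4$. Choose $d_i\in T$ with $d_i^3=c_i$. Spread the frame at hole $i$ to the three points $v_{ij}$ so that each corner has transport $d_i$. A framed connection is then a collection of transports $g_{ij}=g_{ji}^{-1}$ along the arcs, subject to one relation for each hexagon. Semi-invariants are regular functions on this affine variety.

Let $U$ be the open subset on which all $g_{ij}$ lie in the open Bruhat cell:
$$
g_{ij}=u_{ij}\,n_{ij}\,u_{ji}^{-1},\qquad u_{ij}\in N,\quad n_{ij}=n_{ji}^{-1}\in T\bar w_0 .
$$
Following \cite{FG}, we change the frame at $v_{ij}$ by $u_{ij}$. The arcs now carry $n_{ij}$, the corners at hole $i$ carry elements of $d_iN$, and a hexagon with holes $i,j,k$ in cyclic order gives
\begin{equation}\label{groupoid}
(b_in_{ij})(b_jn_{jk})(b_kn_{ki})=1,
\end{equation}
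where $b_i,b_j,b_k$ are its corner transports.

Conversely, every such collection $(b,n)$ satisfying (\ref{groupoid}) comes from a unique point of $U$. Indeed, $u\mapsto u^{-1}c_iu$ is an isomorphism $N\to c_iN$ because $c_i$ is regular. Hence \emph{the elements $u_{ij}$ are regular functions of the three corner transports at hole $i$}.

\subsection{Edge rescalings}

Let $\pi$ range over the partitions $12|34$, $13|24$, $14|23$. The arc $e_{ij}$ has \emph{type} $ij|kl$. A corner has the type of the arc opposite to it in its hexagon. The curve $\gamma_\pi$ separating the holes according to $\pi$ crosses the four arcs of the other two types and runs parallel to the four corners of type $\pi$.

For $\mathbf z=(z_\pi)\in(\CC^*)^3$, we transform corners and arcs of type $\pi$ by
\begin{equation}\label{shear}
b\mapsto h(z_\pi)\,b\,h(z_\pi)^{-1},\qquad n_{ij}\mapsto h(z_{\pi'}z_{\pi''})\,n_{ij},
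\end{equation}
where $\pi',\pi''$ are the other two partitions. By (\ref{h}), within one hexagon this is the gauge transformation by $h(z_\pi)$ at both ends of the corner of type $\pi$. It therefore preserves (\ref{groupoid}) and defines an action of $(\CC^*)^3$ on $U$. The diagonal subgroup acts by the change of frames $g_{ij}\mapsto h(z)g_{ij}h(z)^{-1}$.

\begin{remark}
For $G=SL_n$, the products $b_in_{ij}$ are anti-triangular transport matrices, and (\ref{groupoid}) is the classical groupoid relation $T_1T_2T_3=1$ of \cite{ChS}. The action (\ref{shear}) multiplies all Fock--Goncharov variables on an edge by a common factor and fixes those inside the triangles.
\end{remark}

\begin{lemma}\label{lem:poly}
For a semi-invariant $s$ and $p\in U$, the Laurent polynomial $S(\mathbf z)=s(\mathbf z\cdot p)$ contains no negative powers of any $z_\pi$.
\end{lemma}

\begin{proof}
By symmetry, take $\pi=12|34$. We let $z=z_\pi$ tend to zero and absorb the other two variables into $p$. Let $\Gamma_{12}$ be the union of $e_{12}$ with the boundary circles $1$ and $2$, and define $\Gamma_{34}$ likewise. The two sides of $\gamma_\pi$ retract to these graphs. By (\ref{h}) and (\ref{shear}), all transports on $\Gamma_{12}\cup\Gamma_{34}$ converge.

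Let $a_i\in d_i^{\pm1}N$ be the transport along the corner of type $\pi$ at hole $i$, taken in the direction of $\gamma_\pi$, at $z=1$. Put $a_i(z)=h(z)a_ih(z)^{-1}$. The holonomy of $\gamma_\pi$ based at $v_{13}$ is
$$
x(z)=a_1(z)\,(n_{14}a_4n_{42})\,a_2(z)\,(n_{23}a_3n_{31}).
$$
The factors in parentheses do not depend on $z$, by (\ref{h}), and they lie in $TN^-$. Thus $x(0)\in\delta N^-$, where
$$
\delta=d_1^{\pm1}\,n_{14}d_4^{\pm1}n_{42}\,d_2^{\pm1}\,n_{23}d_3^{\pm1}n_{31}\in T .
$$
Acting by $z_{13|24}=y$ multiplies $n_{14}$ and $n_{23}$ by $h(y)$ and fixes $n_{42}$ and $n_{31}$. It therefore replaces $\delta$ with $h(y)^2\delta$, which is regular for all but finitely many $y$. So it suffices to show that $s$ stays bounded when $\delta$ is regular.

The holonomy $x'(z)=n_{13}(z)^{-1}x(z)n_{13}(z)$ based at $v_{31}$ can be computed on $\Gamma_{34}$, so it also converges. The limits $x(0)$ and $x'(0)$ have the same class functions and are regular semisimple. Both families can thus be conjugated into $T$ by bounded families. This gives a bounded family $k(z)\in G$ with $x'(z)=k(z)^{-1}x(z)k(z)$.

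Now twist along $\gamma_\pi$ by $k(z)n_{13}(z)^{-1}\in Z_G(x(z))$. This keeps the transports on $\Gamma_{12}\cup\Gamma_{34}$ and makes the transport along $e_{13}$ equal to $k(z)$. The hexagon relations express the other three arc transports through these. The $u_{ij}$ are bounded as well, so all $g_{ij}$ of the twisted connection are bounded. By Lemma~\ref{lem:twist}, the twist did not change $s$.
\end{proof}

We next use the other orderings of eigenvalues. For $\mathbf w=(w_i)\in W^4$, the substitution $g_{ij}\mapsto\bar w_i^{-1}g_{ij}\bar w_j$, $d_i\mapsto w_i^{-1}(d_i)$ gives another open set $U_{\mathbf w}$ with its own action of $(\CC^*)^3$. Lemma~\ref{lem:poly} applies to it as well.

For $g\in N^-TN$, let $[g]_0$ be its $T$-component. The \emph{generalized minors} are the regular functions
$$
\Delta_{u\omega_a,v\omega_a}(g)=[\bar u^{-1}g\bar v]_0^{\omega_a},\qquad u,v\in W,
$$
where $\omega_a$ are the fundamental weights. They contain a transcendence basis of $\CC(G)$ \cite[Theorem 1.12]{FZ}. Let $G_0\subset G$ be the dense open set where all of them are nonzero and their differentials span the cotangent space. It is stable under left and right multiplication by the normalizer of $T$.

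Call a point of $M_\CC$ \emph{general} if it is irreducible, $A_4$ is regular semisimple, and all six $g_{ij}$ lie in $G_0$. With any frames, such a point lies in every $U_{\mathbf w}$. General points fill a dense open set. For $e_{12}$ the condition is clearly generic. For $e_{34}$ it is generic because $A_1A_2$ is generic in $G$, so $A_4$ is generic for fixed $A_3$. Every other arc is carried to one of these two by a braid transformation.

\begin{theorem}\label{th:shear}
Every semi-invariant $s$ is $T^3$-invariant, and so is a function on $M_\CC$. It is invariant under the edge rescalings of every $U_{\mathbf w}$.
\end{theorem}

\begin{proof}
Let $s$ have weights $\nu_i$ under $g_i\mapsto g_it_i$, $i=1,2,3$. On $U_{\mathbf w}$, the function $S$ is homogeneous of degree
$$
\kappa_{\mathbf w}=-\sum_{i=1}^3\nu_i(w_iH).
$$
Lemma~\ref{lem:poly}, applied at a general point where $s\neq0$, gives $\kappa_{\mathbf w}\ge0$. The average of $\kappa_{\mathbf w}$ over $W^4$ is zero, so all $\kappa_{\mathbf w}$ vanish. Hence $S$ is a polynomial of degree zero. Averaging over all but one of the $w_i$ gives $\nu_i(wH)=0$ for all $w$. Since $WH$ spans $\tf$, we get $\nu_i=0$.
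\end{proof}

\section{Casimirs and infinitesimal transitivity}\label{s:Casimirs}

\subsection{Variations of generalized minors}

For a tangent vector $\dot g$ at $g\in G_0$, let $\theta(u,v)\in\tf$ be the logarithmic derivative of $[\bar u^{-1}g\bar v]_0$ along $\dot g$.

\begin{lemma}\label{lem:minors}
If $\langle\theta(u,v),H\rangle$ is the sum of a function of $u$ and a function of $v$, then $\dot g\in\tf g+g\tf$.
\end{lemma}

\begin{proof}
Let $s_a$ be the reflection in the simple root $\alpha_a$. It fixes $\omega_b$ for $b\ne a$, so
\begin{equation}\label{steps}
\theta(us_a,v)=\theta(u,v)+l_a(u)\alpha_a^\vee,\qquad \theta(u,vs_a)=\theta(u,v)+r_a(v)\alpha_a^\vee
\end{equation}
for some scalars $l_a,r_a$. By the hypothesis, $l_a$ does not depend on $v$ and $r_a$ does not depend on $u$. The Fomin--Zelevinsky identity \cite[Theorem 1.17]{FZ} states that
$$
\Delta_{u\omega_a,v\omega_a}\Delta_{us_a\omega_a,vs_a\omega_a}-\Delta_{us_a\omega_a,v\omega_a}\Delta_{u\omega_a,vs_a\omega_a}
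=\pm\prod_{b\ne a}\Delta_{u\omega_b,v\omega_b}^{-\alpha_a(\alpha_b^\vee)} .
$$
Write $\theta=\theta(u,v)$. Both products on the left have logarithmic derivative $2\omega_a(\theta)+l_a(u)+r_a(v)$. The right-hand side is nonzero and has logarithmic derivative $2\omega_a(\theta)-\alpha_a(\theta)$. Therefore
\begin{equation}\label{balance}
\alpha_a(\theta(u,v))+l_a(u)+r_a(v)=0 .
\end{equation}

Adding $\xi g+g\xi'$ to $\dot g$, with $\xi,\xi'\in\tf$, adds $u^{-1}\xi+v^{-1}\xi'$ to $\theta(u,v)$ and preserves the hypothesis. Choose $\xi$ so that all $l_a(1)$ vanish, and then $\xi'$ so that $\theta(1,1)=0$. By (\ref{balance}), all $r_a(1)$ vanish too.

Suppose that $\theta(u,v)$ and all $l_b(u)$, $r_b(v)$ vanish. Then $\theta(us_a,v)=0$ by (\ref{steps}), and all $l_b(us_a)$ vanish by (\ref{balance}). The same argument applies to $vs_a$. By induction, $\theta$ vanishes identically. Thus $\dot g$ annihilates all minors, and $\dot g=0$.
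\end{proof}

\subsection{Semi-invariants are Casimirs}

\begin{theorem}\label{th:Casimir}
Every semi-invariant is algebraic over $\chi^*\CC(T/W)$.
\end{theorem}

\begin{proof}
It suffices to show that, at a general point, $ds$ vanishes along the fiber of $\chi$. We use cohomology with coefficients in the adjoint local system. Modulo conjugations, the tangent space to the fiber is
$$
H^1_{\rm par}=\ker\bigl(H^1(\Sigma)\to H^1(\partial\Sigma)\bigr).
$$
Extend $ds$ from $H^1_{\rm par}$ to a linear form on $H^1(\Sigma)$. By Poincar\'e--Lefschetz duality, this form is the pairing with some $\eta\in H^1(\Sigma,\partial\Sigma)$. In our cell decomposition, $\eta$ is a variation $(\dot g_{ij})$ that satisfies the linearized hexagon relations with the $d_i$ fixed. In the chart $U_{\mathbf w}$, put
$$
\phi_{ij}(w_i,w_j)=\langle\dot n_{ij}n_{ij}^{-1},H\rangle=-\langle\theta_{ij}(w_iw_0,w_j),H\rangle ,
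$$
where $\theta_{ij}$ is the function $\theta$ of $\dot g_{ij}$. Since $w_0H=-H$, we have $\phi_{ij}=\phi_{ji}$.

We compute the pairing of $\eta$ with the variation of $z_\pi$. This variation is a gauge transformation in each hexagon. Its class in $H^1(\Sigma)$ is therefore that of an infinitesimal regluing along the four arcs crossed by $\gamma_\pi$. On $e_{ij}$, oriented from $i$ to $j$, the regluing is given by the flat section equal to $\epsilon_{ij}H$ in the modified frame at $v_{ij}$. Here $\epsilon_{ij}=\pm1$ according as the corner of type $\pi$ at hole $i$ lies to the left or to the right of the arc. The corners of type $\pi$ at the two ends of $e_{ij}$ lie in different hexagons, so $\epsilon_{ij}=\epsilon_{ji}$. The two crossed arcs at one hole have opposite signs.

Up to a sign common to all arcs, the contribution of $e_{ij}$ to the pairing is
$$
\epsilon_{ij}\langle\dot g_{ij}g_{ij}^{-1},\Ad(u_{ij})H\rangle=\epsilon_{ij}\phi_{ij},
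$$
computed in the frames of $U_{\mathbf w}$. The equality holds because $H$ is orthogonal to the Lie algebras of $N$ and $N^-$. Theorem~\ref{th:shear} now gives
\begin{equation}\label{phi}
\phi_{12}+\phi_{34}=\phi_{13}+\phi_{24}=\phi_{14}+\phi_{23}\qquad\text{for all }\mathbf w\in W^4 .
\end{equation}

By (\ref{phi}), the difference $\phi_{ij}(w_i,w_j)-\phi_{ik}(w_i,w_k)$ does not depend on $w_i$. Hence $\phi_{ij}$ is the sum of a function of $w_i$ and a function of $w_j$. Lemma~\ref{lem:minors} gives $\dot g_{ij}=\xi_{ij}g_{ij}-g_{ij}\xi_{ji}$ with $\xi_{ij}\in\tf$, and then
$$
\phi_{ij}=\langle\xi_{ij},w_iH\rangle+\langle\xi_{ji},w_jH\rangle .
$$
So $\langle\xi_{ij}-\xi_{ik},wH\rangle$ does not depend on $w$, which forces $\xi_{ij}=\xi_{ik}$. Thus $\eta$ is an infinitesimal change of the four frames. It lies in the image of $H^0(\partial\Sigma)$ and pairs to zero with $H^1_{\rm par}$.
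\end{proof}

We need two consequences of this theorem and of the factoriality of $\CC[X]$.
\begin{itemize}
\item[(a)] A rational function on $M_\CC$ invariant under $G$ and all Dehn twists is algebraic over $\chi^*\CC(T/W)$. Indeed, its coprime numerator and denominator in $\CC[X]$ are semi-invariants.
\item[(b)] A hypersurface in $M_\CC$, possibly reducible, that is invariant under $G$ and all Dehn twists does not dominate $T/W$. Indeed, its reduced equation $s\in\CC[X]$ is a semi-invariant. It satisfies a polynomial equation over $\CC[T/W]$ with nonzero constant term, and this term vanishes wherever $s$ does.
\end{itemize}

\subsection{Twist vector fields}

For a polynomial class function $\psi$ on $G$, let $\nabla\psi(x)\in\g$ be its gradient. At a regular semisimple $x$, these gradients span the Lie algebra of $Z_G(x)$. The \emph{twist fields} of the standard curve are
$$
(\dot A_1,\dot A_2,\dot A_3)=([\xi,A_1],[\xi,A_2],0),\qquad \xi=\nabla\psi(A_1A_2).
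$$
Those of the other curves are their pullbacks by braid transformations. Let $\LL$ be the Lie algebra of vector fields on $M_\CC$ generated by all twist fields and infinitesimal conjugations. All these fields preserve $\chi$. Let $D\subset M_\CC$ be the closed subset where $\LL$ spans a subspace of dimension less than $\dim M_\CC-r$.

\begin{theorem}\label{th:span}
For all $y$ in a dense Zariski open subset of $T/W$, the set $D\cap\chi^{-1}(y)$ has codimension at least two in $\chi^{-1}(y)$.
\end{theorem}

\begin{proof}
The set $D$ is invariant under $G$ and all Dehn twists. By (b), it suffices to show that $D\ne M_\CC$.

A \emph{move} is either conjugation by an arbitrary element of $G$, or an arbitrary twist along a specified curve at a point where its holonomy is regular semisimple. For a finite sequence of moves, let $Y$ parametrize a starting point $p_0$ together with the group elements used. It is built by repeatedly passing to an open subset and taking a smooth family of connected groups over it. So $Y$ and its generic fibers over $M_\CC$ are smooth and irreducible. Let $Z\subset M_\CC\times M_\CC$ be the closure of the set of pairs (starting point, end point). It is irreducible and contains the diagonal.

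Choose the sequence so that $\dim Z$ is maximal. Adding a move at either end can only enlarge $Z$, and hence does not change it. Therefore $Z$ is invariant under $G$ and the Dehn twists acting on the first factor.

Let $Z_0$ be the generic fiber of $Z$ over the first factor, and let $E\subset\CC(M_\CC)$ be its smallest field of definition containing $\CC$. This field is generated by the coefficients of a reduced Gr\"obner basis of the ideal of $Z_0$. Such a basis is unique, so its coefficients are invariant rational functions. By (a), $E$ has transcendence degree at most $r$. Since $Z$ contains the diagonal, the generic point of $M_\CC$ lies on the $E$-variety $Z_0$. Hence $\dim Z_0\ge\dim M_\CC-r$.

On the other hand, near a generic $p_0$ the algebra $\LL$ has constant rank and defines a foliation. Moves close to the identity are compositions of flows of fields from $\LL$, so they stay on the local leaf. As the fiber of $Y$ over $p_0$ is irreducible, $\dim Z_0$ is at most the rank of $\LL$ at $p_0$. Thus $p_0\notin D$.
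\end{proof}

\section{The braid-group action for four holes}\label{s:four}

We return to the compact group.

\begin{theorem}\label{th:four}
Let $\C_1,\C_2,\C_3$ be regular classes of $K$. There is a nonzero polynomial class function $P$ such that the pure braid group acts ergodically on $\M$ whenever $P(\C_4)\ne0$ and $\M\neq\emptyset$.
\end{theorem}

\begin{proof}
Choose $P\in\CC[T/W]$ so that $P(y)\ne0$ implies the following, for each ordering of the first three classes:
\begin{itemize}
\item[(i)] $y$ is a regular class and a regular value of $\chi$;
\item[(ii)] $D\cap\chi^{-1}(y)$ has codimension at least two in $\chi^{-1}(y)$;
\item[(iii)] the pairs $(A_1,A_2)$ and $(A_3,A_4)$ are irreducible outside a subset of positive codimension in $\chi^{-1}(y)$.
\end{itemize}
This is possible by generic smoothness, Theorem~\ref{th:span}, and the generic irreducibility of both pairs on $M_\CC$.

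By (i), $R$ is a compact connected manifold, and it is the set of real points of the smooth variety $\chi^{-1}(y)$. A complex subvariety of codimension $k$ meets $R$ in a semialgebraic set of real codimension at least $k$. By (ii), $R\setminus D$ is connected and has full measure.

Let $f$ be a bounded measurable function on $R$ invariant under $K$ and pure braids. By (iii) and (\ref{dmu}), the map $x=A_1A_2:R\to K$ is a submersion almost everywhere. So $x$ generates a dense subgroup of the torus $Z_K(x)$ almost everywhere. On almost every twist orbit of this torus, the Dehn twist is then an ergodic translation. By Fubini's theorem, $f$ is invariant almost everywhere under the flows of the twist fields with $\psi$ real on $K$. The same holds for every other curve.

Thus $f$, as a distribution, is annihilated by the generators of $\LL$, and hence by all of $\LL$. These fields span the complexified tangent space of $R$ at every point of $R\setminus D$. Therefore $f$ is constant almost everywhere.
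\end{proof}

Ergodicity fails trivially if one of the four classes is central and $\dim\M>0$. It can also fail when no class is central. The next example is obtained from the trivial one in rank three by Katz's middle convolution \cite{Katz}, which commutes with braids \cite{DR}. We verify it directly.

\begin{example}\label{ex:six}
Let $E_1,E_2,E_3$ be the coordinate projectors of $\CC^6=\CC^2\oplus\CC^2\oplus\CC^2$, and let $\Pi$ be an orthogonal projector of rank three. Such $\Pi$ form a manifold of dimension $18$. Those commuting with some nontrivial block-diagonal orthogonal projector form a subset of dimension at most $14$: for the splittings $5+1$, $4+2$, $3+3$, the bounds are $12+2$, $10+4$, $8+6$. So a generic $\Pi$ has no common proper invariant subspace with the $E_j$. Put
$$
Y_j=(1+\Pi)^{1/2}E_j(1+\Pi)^{1/2}\quad(j=1,2,3),\qquad Y_4=-(1+\Pi).
$$
This is an irreducible quadruple of Hermitian matrices with zero sum. For generic $\Pi$, the eigenvalue multiplicities are $(4,1,1)$ for $Y_1,Y_2,Y_3$ and $(3,3)$ for $Y_4$.

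The map $(k_j)\mapsto\varepsilon^{-1}\log\prod_j k_je^{i\varepsilon Y_j}k_j^{-1}$ from $U(6)^4$ to $\mathfrak{su}(6)$ extends smoothly to $\varepsilon=0$. There it vanishes at $k_j=1$ and is a submersion at that point. So for small $\varepsilon>0$ there are irreducible unitary tuples with product $1$ and $A_j$ conjugate to $e^{i\varepsilon Y_j}$. Their moduli space has dimension $4\cdot18-2\cdot35=2$. Scalar factors with product $1$ move the four classes into $SU(6)$.

We claim that the standard Dehn twist fixes the class of every such irreducible tuple. Let $V_j=\im(A_j-1)$ for $j\le3$. The sum of these three planes is invariant, so $\CC^6=V\oplus V_3$ with $V=V_1\oplus V_2$. In this decomposition,
$$
x=A_1A_2=\begin{pmatrix}p&u\\0&1\end{pmatrix},\qquad A_3=\begin{pmatrix}1&0\\v&q\end{pmatrix}.
$$
The unitary matrix $xA_3$ has two distinct eigenvalues; let $\lambda$ be their product. Then $xA_3+\lambda(xA_3)^{-1}$ is scalar, and its off-diagonal blocks give
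$$
pu=\lambda uq^{-1},\qquad vp=\lambda q^{-1}v .
$$
Hence $t=\operatorname{diag}(p,\lambda q^{-1})$ commutes with $x$ and $A_3$.

Since $x-1=(A_1-1)A_2+(A_2-1)$ and $V_1\cap V_2=0$, the kernel of $x-1$ is the common fixed space $V^\perp$ of $A_1$ and $A_2$. The matrix $t^{-1}x$ preserves this kernel and is the identity on $V$, so it commutes with $A_1$ and $A_2$. The twisted tuple is therefore the conjugate of the original one by $t$, and equivalent unitary representations are unitarily equivalent.

The argument applies to every ordering of the first three classes. So all pure braids act trivially on this two-dimensional moduli space.
\end{example}

\section{Spheres with more holes}\label{s:more}

Call a collection of classes \emph{good} if every bounded Borel function on $R^*$ invariant under $K$ and pure braids is constant almost everywhere. We allow $R^*$ to be empty. By (\ref{braid}), this property does not depend on the order of the classes.

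\begin{lemma}\label{lem:cut}
Let $I$ be a block such that $M_I$ satisfies the hypothesis of Lemma~\ref{lem:dense}. Suppose that, for almost every $a\in M_I$, replacing the classes in $I$ with the single class of $\mu(a)$ gives a good collection. Let $\Omega_I\subset R^*$ be the open set where the entries outside $I$ are irreducible. Then every bounded invariant Borel function $f$ agrees almost everywhere on $\Omega_I$ with a function of $A_I$.
\end{lemma}

\begin{proof}
Move $I$ to the beginning. The fiber of the submersion $\Omega_I\to M_I$ over $a$ is the manifold $F_x$ of irreducible tuples of remaining entries with product $x^{-1}$, where $x=\mu(a)$.

The function $f(a,\cdot)$ on $F_x$ is invariant under conjugation by $\exp\z(a)$. It is also invariant under conjugation by $x$, which is the Dehn twist around the block up to an overall conjugation and inversion. The action of $Z_K(x)$ on $L^1_{\rm loc}(F_x)$ is continuous. By Lemma~\ref{lem:dense}, for almost every $a$ the function $f(a,\cdot)$ is therefore $Z_K(x)$-invariant up to a null set.

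It thus defines a $K$-invariant function on $K\times_{Z_K(x)}F_x$, which is the manifold $R^*$ of the shorter collection. This function is invariant under pure braids on the remaining strands, so it is constant almost everywhere. Fubini's theorem completes the proof.
\end{proof}

\begin{theorem}\label{th:five}
If at least five of the classes $\C_1,\dots,\C_m$ are regular and $\M\ne\emptyset$, then the action of the pure braid group on $\M$ is ergodic and weakly mixing.
\end{theorem}

\begin{proof}
We first show by induction on $m$ that the collection is good. Order the classes so that $\C_1$ and $\C_3$ are regular and, if $m\ge6$, five classes other than $\C_2$ are regular.

Lemma~\ref{lem:cut} applies to both blocks $\{1,2\}$ and $\{2,3\}$. For $m\ge6$, the shorter collection has five regular classes for almost every $a$, by Lemma~\ref{lem:dense}, and we use the induction hypothesis. For $m=5$, the product map of the block is a submersion almost everywhere. So $\mu(a)$ avoids the hypersurface of Theorem~\ref{th:four} for almost every $a$.

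Let $\Omega\subset R^*$ be the set where $(A_4,\dots,A_m)$ is irreducible. By Lemma~\ref{lem:codim}, it is connected and has full measure. An invariant function satisfies
$$
f=F(A_1,A_2)=F'(A_2,A_3)
$$
almost everywhere on $\Omega$. The projection $\Omega\to\C_1\times\C_2\times\C_3$ is a submersion, so locally $f$ depends on $A_2$ only. Being invariant under conjugation, it is locally constant, and hence constant, almost everywhere. This proves ergodicity when $R^*\ne\emptyset$.

Suppose now that $R^*=\emptyset$. On the principal stratum, $\z(A)$ is conjugate to a fixed abelian subalgebra $\z$, as in Lemma~\ref{lem:strata}. Let $L$ be its centralizer. The group $L'=[L,L]$ is simply connected. Every point of the principal stratum is represented by a tuple in $L$ with $\z(A)=\z$.

Each $\C_i\cap L$ is a finite union of $L$-classes. For a choice of these $L$-classes, we may remove central factors with product $1$. The tuples with product $1$ then form a space $R$ for $L'$, still with five regular classes. The condition $\z(A)=\z$ means irreducibility for $L'$.

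The principal stratum of $\M$ is thus covered by the images of finitely many moduli spaces of irreducible $L'$-connections. Each image is closed in the stratum, by compactness. Two images that meet coincide, because the conjugating element normalizes $\z$ and hence $L$. By connectedness there is only one image. The map onto it is equivariant, semialgebraic and finite-to-one, so it preserves null sets in both directions. Ergodicity for $L'$ therefore implies ergodicity on $\M$.

Finally, $\M\times\M$ is a moduli space for $K\times K$ with five regular classes. Its ergodicity is weak mixing of $\M$.
\end{proof}

\begin{theorem}\label{th:many}
Let $K$ be simple. If at least $7\dim K$ of the classes are noncentral and $R^*\neq\emptyset$, then the pure braid group acts ergodically on $\M$.
\end{theorem}

\begin{proof}
Put $b=\dim K$. Every irreducible tuple contains an irreducible subtuple of length at most $b$: choose entries one at a time so that the fixed subspace decreases. Also, a product of $b$ noncentral classes contains an irreducible tuple. Indeed, the subspace fixed by a whole noncentral class is a proper ideal, hence zero. So each successive class has an element that decreases a given nonzero fixed subspace.

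We prove, by descending induction on $k\le5$, that a collection with $k$ distinguished regular classes and $(7-k)b$ further noncentral classes is good. The case $k=5$ is Theorem~\ref{th:five}, and the case $k=0$ is our assertion.

Let $k\le4$, and take a point of $R^*$. Choose an irreducible subtuple of length at most $b$. Since $(7-k)b\ge3b$, we can choose $2b$ of the further noncentral entries outside this subtuple. Move them to the beginning by the transformations (\ref{braid}), which leave the other entries unchanged. Split them into two blocks $I$ and $J$ of length $b$.

Replacing either block with a regular class gives a good collection, by the induction hypothesis. By Lemmas~\ref{lem:dense} and~\ref{lem:cut}, near our point an invariant function is almost everywhere both a function of $A_I$ and a function of $A_J$. The projection to $M_I\times M_J$ is a submersion there, so the function is locally constant almost everywhere. Since $R^*$ is connected, it is constant.
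\end{proof}

\section{Concluding remarks}\label{s:conclusion}

Goldman's conjecture in genus zero holds for all regular boundary data once there are five holes, and Example~\ref{ex:six} shows that it does not hold for all boundary data. By Theorem~\ref{th:many}, for a simple group any counterexample containing irreducible connections has fewer than $7\dim K$ noncentral classes.

We have not classified the exceptional collections. In particular, we leave open the case of four regular classes on the hypersurface $P=0$. The degeneration in Lemma~\ref{lem:poly} works for every regular $c_4$. The main reason for letting $c_4$ vary is that $\CC[X]$ is then factorial, so that an invariant hypersurface has a semi-invariant equation. It is also natural to ask whether, for $SU(n)$, every counterexample containing irreducible connections comes from a three-holed sphere by middle convolution.

\end{document}
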